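\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}

\newcommand{\poly}{\mathsf{poly}}
\newcommand{\polylog}{\mathsf{polylog}}
\newcommand{\occ}{\mathsf{occ}}
\newcommand{\name}{\mathsf{name}}
\newcommand{\Cut}{\mathsf{Cut}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}

\title{Frequent and Rare Substrings: Near-Optimal Deterministic Document Exchange and Binary Codes for Block Edit Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

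\begin{document}
\maketitle

\begin{abstract}
Alice holds an $n$-bit string. Bob holds a copy that has suffered at most $k$ block insertions, block deletions and block transpositions, with at most $t$ bits inserted or deleted. The shortest sketch from which Bob can recover Alice's string has $\Theta(k\log n+t)$ bits, and the least redundancy of a binary code for these errors has the same order. Cheng, Jin, Li and Wu gave a deterministic polynomial-time protocol that exceeds this bound by a factor $\log^2\frac{n}{k\log n+t}$, and an explicit code with redundancy $O(k\log n\log\log\log n+t)$.

We give a deterministic polynomial-time protocol with sketch size $O(k\log n\log\log n+t)$ and an explicit code with redundancy $O(k\log n\log^*n+t)$. When there are no transpositions we obtain $O(k\log n+t)$ for both problems. In particular, deterministic document exchange for $k$ ordinary edit errors takes $O(k\log n)$ bits, which is optimal for $k\le n^{1-\eps}$. The previous bound with running time polynomial in both $n$ and $k$ was $O(k\log^2\frac nk)$.
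\end{abstract}

\section{Introduction}

Two copies of a file drift apart when one of them is edited, and a message is altered when a channel loses, adds or reorders data. Two standard problems ask how few bits are needed to undo such changes.

\begin{itemize}
\item \emph{Document exchange.} Alice has $x\in\{0,1\}^n$ and Bob has a corrupted version $y$. Without seeing $y$, Alice sends one message, the \emph{sketch}, from which Bob must compute $x$.
\item \emph{Error correcting codes.} Alice maps an $n$-bit message to a codeword, an adversary corrupts the codeword, and Bob must compute the message. The \emph{redundancy} is the codeword length minus $n$.
\end{itemize}

We call a solution \emph{explicit} if both parties are deterministic and run in time $\poly(n)$, with an exponent independent of the number of errors. Document exchange is the more demanding problem, because Alice does not get to choose her string.

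\paragraph{Document exchange.}
For $k$ single-bit insertions and deletions the optimal sketch has $\Theta(k\log\frac nk)$ bits, and graph coloring attains this inefficiently \cite{Lev66,Orl91}. Belazzougui \cite{Bel15} gave an explicit protocol with $O(k^2+k\log^2n)$ bits. Cheng, Jin, Li and Wu \cite{CJLW18} and Haeupler \cite{Hae19} independently reduced this to $O(k\log^2\frac nk)$, which to our knowledge is still the best explicit bound. Haeupler also reached the optimum with a randomized protocol. Deterministic sketches of $O(k\log n)$ bits are known for constant $k$, with running time $n^{O(k)}$; see \cite{SGB20}, and \cite{NRBW26} for bursts of bounded length.

\paragraph{Error correcting codes.}
For the same errors, \cite{CJLW18} constructs explicit codes with redundancy $O(k\log n)$. The encoder masks the message so that it has no long repeats, and so the construction does not give a document exchange protocol. Recent work determines better leading constants when $k$ is fixed \cite{EG26,GSY26,XC26}.

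\paragraph{Model of the adversary.}
We use the model of Cheng, Jin, Li and Wu \cite{CJLW19}. A \emph{$(k,t)$ block edit adversary} makes at most $k$ operations. An operation inserts a block, deletes a block, or moves a block to another place (a \emph{block transposition}). At most $t$ bits are inserted or deleted in total, while a moved block may have any length. For $k\le\alpha n/\log n$ and $t\le\beta n$, with suitable constants $\alpha,\beta$, the optimum for both problems is $\Theta(k\log n+t)$ \cite{CJLW19}.

\paragraph{Related previous work on block transpositions.}
Schulman and Zuckerman \cite{SZ99} constructed constant-rate codes that tolerate transpositions. The randomized protocols of Irmak, Mihaylov and Suel \cite{IMS05} and of Jowhari \cite{Jow12} also tolerate them, with about $k\log^2n$ bits. The closest work is \cite{CJLW19}. It gives an explicit protocol with sketch size $O((k\log n+t)\log^2\frac{n}{k\log n+t})$ and an explicit code with redundancy $O(k\log n\log\log\log n+t)$. We know of no later improvement to either bound for general $k$ and $t$.

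\subsection{Our results}

Throughout, $k\ge1$ and $k\log n+t\le n$. For larger parameters Alice may as well send $x$.

\begin{theorem}\label{thm:moves}
There is an explicit document exchange protocol against a $(k,t)$ block edit adversary with sketch size
\[
O\Big(k\log n\cdot\min\Big\{\log\log n,\ \log\frac{2n}{k\log n+t}\Big\}+t\Big).
\]
\end{theorem}

The overhead on $k\log n$, which is as large as $\log^2n$ in \cite{CJLW19}, is thus at most $\log\log n$, and there is no overhead on $t$. Without transpositions we remove the overhead altogether.

\begin{theorem}\label{thm:ordered}
There is an explicit document exchange protocol with sketch size $O(k\log n+t)$ against a $(k,t)$ block edit adversary who makes no transpositions.
\end{theorem}

\begin{corollary}
There is an explicit document exchange protocol for $k$ edit errors with sketch size $O(k\log n)$. For every constant $\eps>0$ this is optimal up to a constant factor when $k\le n^{1-\eps}$.
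\end{corollary}

By the reduction in \cite{Hae19}, the corollary also gives explicit \emph{systematic} codes for $k$ edit errors with redundancy $O(k\log n)$. For block edit errors we obtain the following codes.

\begin{theorem}\label{thm:codes}
There is an explicit binary code with message length $n$ and redundancy $O(k\log n\log^*n+t)$ against a $(k,t)$ block edit adversary. If the adversary makes no transpositions, redundancy $O(k\log n+t)$ suffices.
\end{theorem}

\subsection{Overview of our techniques}

Let $K=k+t/\log n$, so that the optimal sketch consists of $O(K)$ words of $\log n$ bits.

\paragraph{Document exchange.}
The protocols of \cite{IMS05,CJLW18,Hae19,CJLW19} halve the blocks of $x$ repeatedly and pay for $K$ hash values at each of up to $\log n$ levels. If $x$ has no long repeats, most levels can be skipped: cut $x$ at places chosen by content, and reconcile the \emph{set} of overlapping blocks. This idea appears in \cite{ACT06,ST19} and in the codes of \cite{CJLW18,CJLW19}. Repeats defeat it, since the set no longer determines the order of the blocks.

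Our starting point is that a repeated substring is hard to destroy. If it occurs $T$ times, the adversary needs $\Omega(T)$ errors to change its count by $T/4$. So for $T=\polylog(n)$ we can afford to send the frequent substrings level by level, with only $O(K/T)$ corrections per level. The difficulty is that Bob must learn \emph{exactly} which substrings count as frequent, and one error can push many counts across the threshold. We therefore count only \emph{windows}, a hierarchy of locally defined substrings in which at most $29$ pairwise non-nested members pass through any point. The borderline between frequent and rare windows can then be sent with $O(K)$ corrections for all levels together.

After this first stage, $x$ splits into \emph{units}. Each unit is a concatenation of $\polylog(n)$ strings known to Bob, and it occurs fewer than $T$ times. It remains to send the order of the units and then their contents.

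With transpositions, we send the order in $O(\log T)$ rounds. Each round follows majority successors and halves the largest multiplicity. The contents take $O(\log\log n)$ levels of halving. At each level Bob matches blocks by a linear program, which avoids the growth of errors that costs \cite{CJLW19} a logarithmic factor.

Without transpositions both tasks take $O(1)$ rounds. As in the second stage of the code in \cite{CJLW18}, we split each block into many parts and pack their short fingerprints into one word. That construction relies on a pseudorandom input. We show that it is enough for the units to be rare.

The local cutting rules come from deterministic coin tossing \cite{CV86}, color reduction \cite{Lin92} and locally consistent parsing \cite{MSU97,CM07}. Periodic stretches are set aside as in string synchronizing sets \cite{KK19}.

\paragraph{Error correcting codes.}
We follow \cite{CJLW18,CJLW19} in masking the message and appending a sketch marked by buffers. Coin tossing at scale $\log n$ lets us send a masked string with a single set reconciliation.

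\subsection{Discussions and open problems}

We do not reach $O(k\log n+t)$ in the presence of transpositions. The factor $\log\log n$ enters in both Lemma~\ref{lem:rare} and Lemma~\ref{lem:refine}, and the factor $\log^*n$ for codes enters in Lemma~\ref{lem:distinct}. We have no evidence that either factor is necessary. For ordinary edit errors, an explicit protocol with $O(k\log\frac nk)$ bits remains open when $k=n^{1-o(1)}$.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:stage} gives the first stage, which both protocols share. Sections~\ref{sec:moves}, \ref{sec:ordered} and~\ref{sec:codes} prove Theorems~\ref{thm:moves}, \ref{thm:ordered} and~\ref{thm:codes}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Logarithms are to base $2$, $n$ is sufficiently large, and $\ell=\lfloor\log n\rfloor$. A \emph{string} is binary, and a \emph{word} may be over any alphabet. Substrings and subwords are contiguous. We write $W[i,j)$ for the subword of $W$ from position $i$ to position $j-1$, and $\occ_w(v)$ for the number of occurrences of $v$ in $w$, overlaps allowed. A \emph{run} is a stretch of equal consecutive symbols. The \emph{span} of some intervals is the smallest interval containing them.

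\subsection{Block edit errors}

\begin{definition}
Two words are \emph{$(m,\rho)$-close} if each contains at most $m$ disjoint intervals, called \emph{pieces}, such that there is a content-preserving bijection between the two sets of pieces, and each word has at most $\rho$ symbols outside its pieces. They are close \emph{in order} if the bijection preserves the order of the pieces.
\end{definition}

An operation of the adversary cuts the current string in at most three places. Hence $(k,t)$ block edit errors produce a string that is $(3k+1,t)$-close to the original, and in order if there are no transpositions. After renaming $k$, it suffices to give protocols for close strings. In Sections~\ref{sec:stage}--\ref{sec:ordered} we assume that $x$ and $y$ are $(k,t)$-close and $k\log n+t\le n$, so $|y|\le2n$. We put $K=k+t/\log n$.

\subsection{Set reconciliation and hashing}

\begin{theorem}[BCH syndromes; see \cite{DORS08}]\label{thm:sets}
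For $b\ge1$ and $d\ge0$, every set $A\subseteq\{0,1\}^b$ has a sketch of $d(b+1)$ bits, such that $A$ can be computed from the sketch and any $A'\subseteq\{0,1\}^b$ with $|A\Delta A'|\le d$. Both algorithms are deterministic and take time $\poly(b,d,|A|,|A'|)$.
\end{theorem}

The decoder finds roots in characteristic two, which can be done deterministically \cite{Ber70}. We say that Alice \emph{sends $A$ with capacity $d$}, and we call $A'$ Bob's \emph{guess}. A table is sent as its set of (index, value) pairs. Our protocols have several steps, but everything Alice sends depends only on $x,k,t$, so it forms a single sketch.

\begin{lemma}\label{lem:prime}
Given $m$ nonzero integers of absolute value below $2^B$, some prime $p\le(mB+2)^2$ divides none of them.
\end{lemma}
\begin{proof}
Each integer has fewer than $B$ prime factors, and the $j$-th prime is at most $j^2+1$.
\end{proof}

Encode words as distinct integers. If $W$ has a $\poly(n)$-bit encoding, the lemma gives a prime $p\le\poly(n)$ for which $\name(v)=(|v|,\,v\bmod p)$ is injective on the subwords of $W$. We call these \emph{names for $W$}; they have $O(\log n)$ bits. Alice finds and sends $p$, after which Bob can name any word. A word that does not occur in $W$ may share its name with one that does.

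\begin{theorem}[\cite{AGHP92}]\label{thm:aghp}
For all $N$, $\kappa$ and $\eps>0$ there is a generator of $N$ bits with seed length $O(\log\frac{\kappa\log N}{\eps})$, computable in time $\poly(N,1/\eps)$, under which any $\kappa$ output bits take any given value with probability at most $2^{-\kappa}+\eps$.
\end{theorem}

\subsection{Local marks}

\begin{lemma}\label{lem:marks}
For $\tau,B\ge1$ there are a number $\Lambda(\tau,B)=\poly(\tau,\log B)$ and a polynomial-time rule that marks some positions of any word $W$ over $\{0,1\}^B$, with the following properties. Let $\Cut_\tau(W)$ be the word whose symbols are the parts obtained by cutting $W$ just before each mark.
\begin{enumerate}[label=(\alph*),nosep]
\item Position $j$ is unmarked unless $[j-6\tau,j+6\tau]$ lies in $W$. In that case its status depends only on the content of this interval.
\item Marks are more than $\tau$ apart. If $W$ has a mark, then every part has more than $\tau$ symbols.
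\item An interval without marks has content $uvu'$, where $|u|,|u'|\le\Lambda(\tau,B)$ and $v$ has a period of at most $\tau$.
\item If $W,W'$ are $(m,\rho)$-close with $m\ge1$, then $\Cut_\tau(W),\Cut_\tau(W')$ are $(m,\frac{\rho}{\tau+1}+O(m))$-close, and in order if $W,W'$ are.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a^0_j$ be $W[j,j+3\tau)$, read as an integer. For $r=0,1$, let $p$ be the least prime that divides no nonzero difference $a^r_j-a^r_{j'}$ with $j<j'\le j+\tau$, and set $a^{r+1}_j=p^2+(a^r_j\bmod p)$. This number determines $p$ and the residue. So two different labels at distance at most $\tau$ remain different. By Lemma~\ref{lem:prime}, $a^1_j$ has $O(\log(2\tau B))$ bits and $a^2_j\le\Gamma$ for some $\Gamma=\poly(\tau,\log B)$.

Give $j$ the color $0$ if $W[j,j+3\tau)$ has a period of at most $\tau$, and the color $a^2_j>0$ otherwise. Mark $j$ if $[j-6\tau,j+6\tau]$ lies in $W$ and the color of $j$ exceeds every other color within distance $\tau$. This gives (a) and (b).

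If $0<|j-j'|\le\tau$ and $a^0_j=a^0_{j'}$, then both positions have color $0$. So a positive color differs from all other colors within distance $\tau$. Starting from a positive color and moving to larger ones, we reach a mark, or come within $6\tau$ of an end of $W$, in at most $\Gamma$ steps. Hence, in an interval without marks, every position farther than $(\Gamma+7)\tau$ from both ends has color $0$. For two adjacent such positions, the subwords of length $3\tau$ overlap in at least $2\tau$ symbols, so they have the same least period by the theorem of Fine and Wilf \cite{FW65}. This proves (c).

For (d), a position farther than $6\tau$ from both ends of its piece is marked in both words or in neither. The parts between the first and the last such mark of a piece form a new piece. The other marks lie in at most $m+1$ intervals of total length $\rho+O(\tau m)$. By (b) there are at most $\frac{\rho}{\tau+1}+O(m)$ of them, and at most $m+1$ further parts lie outside the new pieces.
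\end{proof}

\section{Stage I: learning the frequent substrings}\label{sec:stage}

\subsection{Windows}

Encode each string of length at most $2n$ as a symbol of $2n+1$ bits, and put $\Lambda=\Lambda(1,2n+1)=\polylog(n)$.

\begin{construction}[Windows]
Let $w$ be a string of length at most $2n$. Its \emph{windows} of level $0$ are its single positions. Given the level-$i$ windows $W_1,W_2,\ldots$ from left to right, apply Lemma~\ref{lem:marks} with $\tau=1$ to the word formed by their contents. For every two consecutive marks $j<j'$, the span of $W_{j-6},\ldots,W_{j'+6}$ is a window of level $i+1$, and these windows are its \emph{children}.
\end{construction}

Within a level, both the starts and the ends of the windows increase strictly. Each level has at most half as many windows as the one below, so there are $O(\log n)$ levels. A window of level at least $i$ is the span of consecutive level-$i$ windows. In particular, a window properly inside another has a lower level.

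\begin{lemma}\label{lem:windows}
The windows of $w$ have the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item The level-$i$ windows of $w$ inside an interval $I$ are exactly the level-$i$ windows of the string $w[I]$.
\item A window of level below $i$ inside the span of some consecutive level-$i$ windows lies inside one of them. In particular, a window properly inside another lies inside one of its children.
\item At most $29$ pairwise non-nested windows contain any given position.
\item The contents of the children of a window form $O(\Lambda)$ runs and determine the content of the window.
\item Cut $w$ just before the start of each window that is maximal under inclusion. The resulting strings form $O(\Lambda\log n)$ runs.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use induction on $i$. The level-$i$ windows inside $I$ are consecutive. A window of the next level lies inside $I$ exactly when its children do, and its children include all the context that determines its two marks and the absence of marks between them.

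(b) The children of consecutive level-$i$ windows form a consecutive range with the same span. Every level-$(i-1)$ window inside that span belongs to the range. For lower levels, apply induction to the range.

(c) We first show that if the $a$-th and $(a+d)$-th windows of a level intersect, then $d\le14$. This is clear at level $0$. At a higher level, the last child of the former and the first child of the latter have indices that differ by at least $2(d-1)-12$. By induction this is at most $14$, so $d\le14$.

Now take a non-nested family through one position, and let $W$ be a member of lowest level $i$. Every other member either starts inside $W$ after the start of $W$, or ends inside $W$ before the end of $W$. Its endpoints are endpoints of level-$i$ windows, so there are at most $14$ possible starts and $14$ possible ends. Non-nested windows have different starts and different ends.

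(d) The first claim is Lemma~\ref{lem:marks}(c). Define the \emph{head} of a window as its prefix that stops just before the next window of the same level. At level $0$ this is the whole window. At higher levels the next window starts at the thirteenth child from the end, so by (a) the head is determined by the content. A window consists of the heads of all its children but the last, followed by the last child.

(e) By (b), a window is maximal exactly when it is not a child. At each level such windows lie in at most two intervals without marks, apart from at most one marked window. So they form $O(\Lambda)$ runs of consecutive windows with equal content. Suppose two consecutive level-$i$ windows are both maximal. A maximal window starting strictly between their starts would have a lower level and lie in their span, contradicting (b). Thus all windows of a run except the last contribute consecutive copies of the same head. Sum over the levels.
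\end{proof}

By (a), if a string is the content of a window, then all its occurrences in all strings are windows of the same level. We call it a \emph{window string}. A string is \emph{long} if it has more than $\ell$ bits. An \emph{antichain} is a set of strings none of which is a substring of another. The window strings of one level form an antichain.

Cut the parts of $x$ and $y$ outside the pieces into \emph{chunks} of at most $\ell$ bits, so that each string consists of $O(K)$ pieces and chunks.

\begin{lemma}\label{lem:counts}
Every antichain $\mathcal A$ of long window strings satisfies $\sum_{v\in\mathcal A}|\occ_x(v)-\occ_y(v)|=O(K)$.
\end{lemma}
\begin{proof}
Occurrences inside pieces cancel. Any other occurrence of a long string contains the first position of a piece or chunk. By Lemma~\ref{lem:windows}(c), each of these $O(K)$ positions lies in at most $29$ occurrences of members of $\mathcal A$.
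\end{proof}

\subsection{Sending the dictionary}

Let $T=4\Lambda\ell$. For $w\in\{x,y\}$, a window string $v$ is \emph{$w$-good} if $|v|\le\ell$ or $\occ_w(v)\ge T$. Every window inside a $w$-good string is $w$-good. We call $v$ \emph{$w$-critical} if it is not $w$-good, $\occ_w(v)\ge T/2$, and all windows properly inside it are $w$-good. The $w$-critical strings form an antichain $C_w$ of long strings.

\begin{lemma}\label{lem:critical}
$|C_x\Delta C_y|=O(K)$.
\end{lemma}
\begin{proof}
By symmetry we consider $v\in C_x\setminus C_y$. By Lemma~\ref{lem:counts}, only $O(K)$ such $v$ have $\occ_x(v)\ne\occ_y(v)$. For the others, $T/2\le\occ_y(v)<T$, so some window properly inside $v$ is not $y$-good. Let $u$ be a minimal one. Since $\occ_y(u)\ge\occ_y(v)\ge T/2$, we have $u\in C_y$. Also $u$ is long and $x$-good, so $\occ_x(u)\ge T>\occ_y(u)$. Lemma~\ref{lem:counts}, applied to $C_y$, leaves $O(K)$ possibilities for $u$.

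Fix $u$. It occurs fewer than $T$ times in $y$, and each occurrence lies in at most $29$ occurrences of members of $C_x$. Each $v$ that gives rise to $u$ accounts for at least $T/2$ of the latter. So there are at most $58$ such $v$.
\end{proof}

From now on \emph{good} means $x$-good. Let $H_i$ be the set of long good window strings of level $i$, so $H_0=\emptyset$. Once $H_{i-1}$ is known, a level-$i$ window string with good children has a \emph{description} of $O(\Lambda\log n)$ bits, by Lemma~\ref{lem:windows}(d). The description lists the runs of children, giving each child literally or by its rank in $H_{i-1}$.

\begin{construction}[Stage I]\label{con:stage}
Use names for $x$.
\begin{enumerate}[nosep]
\item Alice sends $\name(C_x)$ with capacity $O(K)$. Bob's guess is $\name(C_y)$.
\item For $i=1,2,\ldots$, Alice sends the descriptions of $H_i$ with capacity $\lfloor cK/T\rfloor$, for a large constant $c$. Bob's guess $H_i'$ consists of the long level-$i$ window strings $v$ such that $\occ_y(v)\ge3T/4$, all children of $v$ are good, and $\name(v)\notin\name(C_x)$.
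\end{enumerate}
\end{construction}

\begin{lemma}\label{lem:dictionary}
Stage I uses $O(K\log n)$ bits, and Bob learns every $H_i$.
\end{lemma}
\begin{proof}
Step 1 succeeds by Lemma~\ref{lem:critical}. Suppose Bob knows $H_{i-1}$, so that he can compute $H_i'$. Let $v$ be a long level-$i$ window string with $|\occ_x(v)-\occ_y(v)|\le T/4$.

If $v\in H_i$, then $\occ_y(v)\ge3T/4$ and the children of $v$ are good. Moreover $v$ is a substring of $x$ outside $C_x$, so its name is not in $\name(C_x)$. Thus $v\in H_i'$. Conversely, if $v\in H_i'$, then $\occ_x(v)\ge T/2$, all windows properly inside $v$ are good, and $v\notin C_x$. Thus $v\in H_i$.

Lemma~\ref{lem:counts} now gives $|H_i\Delta H_i'|=O(K/T)$, so Step 2 succeeds. Its total cost is $O(\log n)\cdot(cK/T)\cdot O(\Lambda\log n)=O(K\log n)$.
\end{proof}

\subsection{Tokens and units}

Let $\cD$ be the set of strings of length at most $2n$ that are substrings of $uuu\cdots$, where $|u|\le\ell$ or $u$ is a substring of a member of some $H_i$. We call these strings \emph{simple}. The set $\cD$ is closed under substrings and has $\poly(n)$ members. After Stage I both parties can list it, so a simple string can be specified by its $O(\log n)$-bit rank. If $x$ is simple, Alice sends its rank and we are done. Assume from now on that it is not.

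\begin{construction}[Tokens]
For $w\in\{x,y\}$, an \emph{atom} is a good window of $w$ that lies in no larger good window. Cut $w$ just before the start of each atom to obtain \emph{segments}. Merge each maximal run of equal segments into one \emph{token}. Let $X$ and $Y$ be the words of tokens of $x$ and $y$. A word of tokens \emph{spells} the concatenation of its tokens.
\end{construction}

Single positions are good, so the atoms cover $w$. They are pairwise non-nested. Hence each segment is a prefix of its atom, and each token is simple.

\begin{lemma}\label{lem:tokens}
There is $R=\polylog(n)$, with $R\ge\log^2n$, for which the following hold.
\begin{enumerate}[label=(\alph*),nosep]
\item Any $R$ consecutive tokens of $X$ spell a string that occurs fewer than $T$ times in $x$.
\item $X$ and $Y$ are $(k,O(kR+t))$-close, and in order if $x$ and $y$ are. Their tokens outside the pieces can be grouped into $O(K)$ intervals, called \emph{scraps}, each of which has at most $R$ tokens and spells a simple string.
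\end{enumerate}
\end{lemma}

\begin{proof}
We claim that \emph{if all windows inside an interval $I$ of $w$ are good, then $O(\Lambda\log n)$ tokens start in $I$}. At most $29$ atoms start in $I$ and end after it. The atoms inside $I$ are consecutive; let $J$ be their span. Every window inside $J$ lies in an atom. If that atom precedes those inside $I$, the window also lies in the first of them, and symmetrically on the right. So the atoms inside $I$ are exactly the maximal windows of $w[J]$, and the claim follows from Lemma~\ref{lem:windows}(e).

Choose $R\ge\log^2n$ larger than the bound in the claim. Then $R$ consecutive tokens contain a window that is not good, which proves (a).

For (b), fix a piece $P$ of $x$ and $y$. Its \emph{left margin} is its longest prefix that is covered, in $x$ or in $y$, by one good window starting before $P$. Define the right margin symmetrically. A margin is simple, and all windows inside it are good. Let $M$ be the part of $P$ outside both margins.

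A good window that meets $M$ lies inside $P$, and so is a good window of both strings. Hence the atoms starting in $M$ are the same in $x$ and $y$. Let $c_1<\cdots<c_m$ be their starts. For $1<j<m$, whether a token starts at $c_j$ depends only on the segments $[c_{j-1},c_j)$ and $[c_j,c_{j+1})$, so the answer is the same in both strings. The tokens between the first and the last such token start, if any, form a piece of $X$ and $Y$. At most three tokens start in the rest of $M$.

Outside these new pieces, each string is therefore cut into $O(K)$ fragments: chunks, substrings of margins, and $O(k)$ substrings of single tokens. Each fragment is simple and contains fewer than $R$ token starts. Make one scrap from the tokens lying wholly inside each fragment, and one scrap from each token that meets several fragments. At most $t$ tokens start in chunks, and $O(kR)$ start in the other fragments.
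\end{proof}

The \emph{units} of $X$ and $Y$ are the symbols of $\Cut_R(X)$ and $\Cut_R(Y)$.

\begin{lemma}\label{lem:units}
There is $Q=\polylog(n)$, with $Q\ge\max\{R,T\}$, such that each unit of $X$ has at most $Q$ tokens. Each unit of $X$ has more than $R$ tokens or is all of $X$. It spells a string of length at least $R$ that occurs fewer than $T$ times in $x$. The words $\Cut_R(X)$ and $\Cut_R(Y)$ are $(k,O(k+t/R))$-close, and in order if $x$ and $y$ are.
\end{lemma}
\begin{proof}
A subword of $X$ with period at most $R$ has fewer than $(T+1)R$ tokens, since otherwise its first $R$ tokens would occur more than $T$ times. Lemma~\ref{lem:marks}(c) now gives $Q$. The remaining claims follow from Lemma~\ref{lem:marks}(b),(d) and Lemma~\ref{lem:tokens}.
\end{proof}

\section{Deterministic document exchange protocol for block edit errors}\label{sec:moves}

\subsection{Words with rare symbols}

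\begin{lemma}\label{lem:rare}
Let $Z,Z'$ be $(m,m)$-close words of length at most $2n$ over $O(\log n)$-bit symbols. Suppose each symbol occurs at most $T$ times in $Z$, where $2\le T\le\polylog(n)$. Then Bob, holding $Z'$, can learn $Z$ in polynomial time from $O(m\log n\log T)$ bits.
\end{lemma}

\begin{proof}
We proceed in rounds. At the start of a round the current words $Z,Z'$ are $(m,\rho)$-close, and each symbol occurs at most $\mu$ times in $Z$. Initially $\rho=m$ and $\mu=T$.

\emph{Step 1.} Alice sends the first symbol of $Z$ and the table that counts its adjacent pairs, with capacity $O(m+\rho)$. This succeeds because pairs inside pieces cancel. If $\mu<2$, these data determine $Z$ and we stop.

\emph{Step 2.} Call a pair \emph{major} if it occurs more than $\mu/2$ times in $Z$. Each symbol begins at most one major pair. Both parties cut their words between all adjacent symbols that do not form a major pair, and we call the parts \emph{strands}. A strand is determined by its first symbol and its length, so it can be written in $O(\log n)$ bits. Let $S,S'$ be the words of strands. A strand inside a piece that contains neither end of the piece is common to both words, so $S,S'$ are $(m,\rho+2m)$-close. Alice sends the set of adjacent pairs of $S$ with capacity $O(m+\rho)$. Bob now knows a directed graph, of out-degree at most $T$, in which $S$ is a walk.

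\emph{Step 3.} Both parties apply $\Cut_1$. By Lemma~\ref{lem:marks}(c), each part of $S$ is a walk consisting of one run and $\poly(\log\log n)$ further steps. It can be described by the rank of its first vertex, the place and length of the run, and $O(\log T)$ bits for each further step. This takes $c\log n$ bits, where $c$ does not depend on the round. If $S$ has only one part, Alice sends its description and we stop. Otherwise each party replaces every part by its canonical description. Bob uses a dummy symbol for parts that have none. These are the words for the next round.

Every part of $S$ has at least two strands, so it contains a pair of $Z$ that is not major. Each new symbol therefore occurs at most $\mu/2$ times in Alice's word. By Lemma~\ref{lem:marks}(d) the new words are $(m,\rho/2+O(m))$-close, so $\rho=O(m)$ in all rounds. Bob can recover $Z$ from Alice's new word. There are $O(\log T)$ rounds, each costing $O(m\log n)$ bits.
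\end{proof}

\subsection{From names to contents}

Let a family of words be closed under subwords and contain all symbols of $v$. The \emph{greedy parse} of $v$ repeatedly removes the longest prefix that belongs to the family. The removed prefixes are the \emph{phrases} of $v$. No factorization into members of the family has fewer factors. The greedy parse of a group of consecutive phrases consists of those same phrases.

\begin{lemma}\label{lem:refine}
Suppose both parties know a list $\cD$ of $\poly(n)$ strings that is closed under substrings and contains all strings of length at most $\ell$. Let $J\ge2$. Suppose $x$ is cut into blocks, each of length at least $J\ell$ and with at most $2^J$ phrases, and Bob knows the sequence of their names for $x$. Then he can learn $x$ in polynomial time from $O(kJ\log n+t)$ more bits.
\end{lemma}

\begin{proof}
Let $\cP_J$ be the given partition. For $j=J-1,\ldots,2$, obtain $\cP_j$ from $\cP_{j+1}$ by splitting every block with $c>2^j$ phrases after its first $\lceil c/2\rceil$ phrases. A block of $\cP_j$ has at most $2^j$ phrases, and it either belongs to $\cP_J$ or has at least $2^{j-1}$ phrases. Every phrase but the last has at least $\ell$ bits. So the blocks of $\cP_j$ have length at least $\lambda_j=\min\{J,2^{j-2}\}\ell$.

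In each of $x$ and $y$, select the first position of every piece, and every $\lambda_j$-th position of every gap outside the pieces, starting with the first. This gives at most $h_j=O(k+t/\lambda_j)$ positions in each string. They meet every interval of length at least $\lambda_j$ that is not inside a piece.

Suppose Bob knows the names in $\cP_j$. He introduces a variable $z_{b,I}\ge0$ for each block $b$ and each interval $I$ of $y$ with the same name. He maximizes $\sum z_{b,I}$ subject to
\[
\sum_Iz_{b,I}\le1\ \text{ for each block }b,\qquad
\sum_{b,\;I\ni q}z_{b,I}\le1\ \text{ for each position }q\text{ of }y.
\]
The blocks inside pieces give a solution of value at least $|\cP_j|-h_j$. An interval inside a piece is a substring of $x$, so if it has the name of $b$, it has the content of $b$. All other intervals together have weight at most $h_j$, by the constraints at the selected positions. So the optimum puts weight at least $|\cP_j|-2h_j$ on correct contents. For all but $4h_j$ blocks, the correct content therefore has weight above $1/2$. Bob guesses for each block the content of weight above $1/2$, if there is one.

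Alice sends a table indexed by $\cP_j$, with capacity $O(h_j)$. For $j>2$, the entry of a block lists the names of its one or two parts in $\cP_{j-1}$. For $j=2$, it lists the ranks of its phrases. An entry has $O(\log n)$ bits and depends only on the content of the block, so Bob recovers the table. The total cost is $O(\log n)\sum_jh_j=O(kJ\log n+t)$.
\end{proof}

\subsection{Document exchange protocol}

\begin{construction}\label{con:moves}
Run Stage I and form the units. Replace each unit by the name of the string it spells, using names for $x$. Send Alice's sequence of names by Lemma~\ref{lem:rare}. Then apply Lemma~\ref{lem:refine} to these strings, with $\cD$ the simple strings and $J=\lceil\log Q\rceil$.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:moves}]
Stage I costs $O(k\log n+t)$. By Lemma~\ref{lem:units}, Lemma~\ref{lem:rare} applies with $m=O(k+t/\log^2n)$ and costs $O(k\log n\log\log n+t)$. Each unit spells a concatenation of at most $Q$ simple strings, of total length at least $R\ge J\ell$. So Lemma~\ref{lem:refine} applies, at the same cost. Every step takes polynomial time.

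For the other bound let $r=k\log n+t$, and assume $\log(2n/r)\le\log\log n$. Put $J=\lceil\log(n/r)\rceil+2$, and cut $x$ into $O(r/\ell)$ blocks of lengths between $2^{J-1}\ell$ and $2^J\ell$. Alice sends all their names in $O(r)$ bits. Then apply Lemma~\ref{lem:refine}, with $\cD$ the strings of length at most $\ell$.
\end{proof}

\section{Document exchange without transpositions}\label{sec:ordered}

\subsection{Refinement in a constant number of levels}

We will use the next lemma twice, so we state it for general words. Let $\cS$ be a family of words that is closed under subwords and can be recognized by both parties in polynomial time. Suppose each member has an $O(\log n)$-bit \emph{code} that both can compute. Different members may share a code.

\begin{lemma}\label{lem:ordered}
Let $\log n\le Q\le\polylog(n)$. Alice and Bob hold words $X$ and $Y$ of length at most $5n$ over $\poly(n)$-bit symbols, and every symbol of $X$ is in $\cS$. Assume the following.
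\begin{enumerate}[label=(\roman*),nosep]
\item Each of $X,Y$ can be cut into at most $K$ intervals, called pieces and scraps. The two words have the same pieces in the same order. Each scrap is in $\cS$ and has length at most $Q$.
\item $X$ is cut into units. Each unit has length at most $Q$, is not in $\cS$, and occurs at most $Q$ times as a subword of $X$. Bob knows the sequence of their names for $X$.
\end{enumerate}
Then, from $O(K\log n)$ more bits and in polynomial time, Bob can learn the codes of a sequence of members of $\cS$ whose concatenation is $X$.
\end{lemma}

We describe the blocks, the matching and the fingerprints, and then bound the errors.

\paragraph{Blocks.}
Parse each unit greedily into members of $\cS$, and let $f=\lfloor\sqrt{\log n}\rfloor$. Let $\cP_0$ be the partition into units. To obtain $\cP_{j+1}$, split every block of $\cP_j$ with $c$ phrases into $\min\{f,\lfloor c/2\rfloor\}$ groups of consecutive phrases, as evenly as possible and by a fixed rule. The split depends only on the content of the block. Every block has at least two phrases, so it is not in $\cS$. For some $J=O(\log Q/\log f)=O(1)$, all blocks of $\cP_J$ have at most three phrases.

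\paragraph{Matching.}
Suppose Bob knows the position, length and a fingerprint of each block of $\cP_j$. A \emph{matching} assigns to some of the blocks disjoint intervals of $Y$, in the same order. Each interval must have the length and fingerprint of its block, and its content must lie outside $\cS$. Bob finds a largest matching by dynamic programming and takes the matched contents as his guesses.

An interval whose content is outside $\cS$ cannot lie inside a scrap. If it is not inside a piece either, it contains the first position of a piece or scrap. So all but $K$ blocks lie inside pieces, and a largest matching misses at most $K$ blocks. For the same reason, at most $K$ matched intervals of $Y$ are not inside pieces.

A matched interval inside a piece has a \emph{source}, the corresponding interval of $X$. The match is \emph{false} if the block and the source have different contents. With $F$ false matches, at most $2K+F$ guesses are wrong or missing. For $j=0$ the fingerprint is the name, so $F=0$.

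\paragraph{Fingerprints for $j\ge1$.}
Cut the positions of $X$ into consecutive \emph{regions} of $L=Q^5$ positions; the last may be shorter. We use one hash for nearby sources and another for distant ones.

For region $m$, consider the subwords of $X$ of length at most $Q$ that start in region $m-1$, $m$ or $m+1$. Let $p_m$ be the least prime modulo which their distinct names, read as integers, remain distinct. By Lemma~\ref{lem:prime}, $p_m\le\poly(Q)$.

Put $b=\lceil\log(L^2Q^2)\rceil$ and $s=\lceil4\log n/\log Q\rceil\le Q$. Let $g$ assign a $b$-bit value to each pair of a position and a name. Position $a$ \emph{collides with} region $m'$ if, for some $\lambda\le Q$ and some $a'$ in that region, the words $v=X[a,a+\lambda)$ and $v'=X[a',a'+\lambda)$ differ but $g(a,\name(v))=g(a,\name(v'))$. We require that
\begin{equation}\label{eq:g}
\text{for all regions $m,m'$, fewer than $s$ positions of region $m$ collide with region $m'$.}
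\end{equation}

Generate the table of $g$ by Theorem~\ref{thm:aghp} with $\kappa=2bs=O(\log n)$ and $\eps=2^{-2bs}$. Any $s$ triples $(a,\lambda,a')$ with distinct $a$ and with $v\ne v'$ involve $2s$ distinct entries. They all collide with probability at most $2\cdot2^{-bs}$. So \eqref{eq:g} fails with probability at most
\[
(5n)^2\,(L^2Q)^s\cdot2\cdot2^{-bs}\le50n^2Q^{-s}<1 .
\]
The seed has $O(\log n)$ bits and \eqref{eq:g} can be checked in polynomial time, so Alice can find a suitable seed.

For a block that starts at position $a$ in region $m$, the fingerprint of a candidate content $v$ is
\[
\big(|v|,\ \name(v)\bmod p_m,\ g(a,\name(v))\big).
\]
It has $O(\log Q)$ bits.

\begin{lemma}\label{lem:false}
For $j\ge1$, a largest matching has $F\le K$ false matches.
\end{lemma}

\begin{proof}
For each block matched inside a piece, let $\varphi$ map its positions to the corresponding positions of its source. Then $\varphi$ is a strictly increasing partial map from the positions of $X$ to themselves. It is undefined at no more than $2KQ$ positions, and hence omits no more than $2KQ$ values.

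Call $a$ \emph{bad} if $\varphi(a)$ is undefined, or $a$ lies in a falsely matched block, or $\varphi(a+1)$ is defined and differs from $\varphi(a)+1$. A jump of the last kind skips a value, so at most $(4K+F)Q$ positions are bad. Call $a$ \emph{safe} if no bad position is within distance $Q$ of it. At most $12Q^2(K+F)$ positions are unsafe. On the positions within distance $Q$ of a safe position, $\varphi$ is a translation that preserves the symbols.

Call $a$ \emph{moved} unless $\varphi(a)$ is defined and equals $a$. Suppose $a$ is moved and $a,\varphi(a),\ldots,\varphi^{Q-1}(a)$ are all safe. Since $\varphi$ is increasing, $a,\varphi(a),\ldots,\varphi^Q(a)$ is strictly monotone. The unit containing $a$ is carried along this sequence and occurs $Q+1$ times in $X$, contradicting (ii). So every moved position reaches an unsafe one in fewer than $Q$ steps. As $\varphi$ is injective, the number $N$ of moved positions satisfies
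\[
N\le12Q^3(K+F).
\]

Consider a false match whose block starts at $a$, in region $m$, and whose source starts at $\varphi(a)$, in region $m'$. The choice of $p_m$ forces $|m-m'|\ge2$. Every position strictly between $a$ and $\varphi(a)$ is moved, again because $\varphi$ is increasing. So each of $m$ and $m'$ is adjacent to a region of $L$ moved positions. Hence $m$ and $m'$ each take at most $2N/L$ values over all false matches. Both are nondecreasing from left to right, so at most $4N/L$ pairs $(m,m')$ arise. By \eqref{eq:g}, each pair accounts for fewer than $Q$ false matches. Therefore
\[
F\le\frac{4NQ}{L}\le\frac{48(K+F)}{Q},
\]
and $F\le K$ because $Q\ge96$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ordered}]
Bob first matches $\cP_0$ and guesses all but $2K$ units correctly. Each wrong unit affects $O(1)$ of the primes $p_m$. Alice sends the table of these primes with capacity $O(K)$, and the seed of $g$.

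For $j=0,\ldots,J-1$, Alice sends with capacity $O(K)$ the table that lists, for each block of $\cP_j$, the fingerprints of its parts in $\cP_{j+1}$. An entry has $O(f\log Q)=O(\log n)$ bits, and Bob can compute it for every block he has guessed correctly. He recovers the table, which also gives him the positions of the blocks of $\cP_{j+1}$. He then matches $\cP_{j+1}$ afresh. By Lemma~\ref{lem:false}, all but $3K$ of his new guesses are correct.

Finally Alice sends with capacity $O(K)$ the table that lists the codes of the phrases of each block of $\cP_J$. There are $O(1)$ tables, each costing $O(K\log n)$ bits.
\end{proof}

\subsection{Document exchange protocol}

To apply Lemma~\ref{lem:ordered} to the tokens, Bob first needs the sequence of unit names. We send it by grouping successors, in the manner of the Burrows--Wheeler transform \cite{BW94}.

\begin{lemma}\label{lem:rareordered}
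If the words $Z,Z'$ in Lemma~\ref{lem:rare} are close in order, then $O(m\log n)$ bits suffice.
\end{lemma}

\begin{proof}
Add a new start symbol and a new end symbol to both words. For each symbol $v$ of $Z$ other than the end symbol, let $L_v$ list the successors of its occurrences from left to right. Let $\hat v$ be a tagged copy of $v$. Form $Z^*$ by concatenating the words $\hat vL_v$ in increasing order of $v$, and form $Z'^*$ likewise. Both have length at most $5n$. One recovers $Z$ from $Z^*$ by beginning at the start symbol and repeatedly moving to the first unread entry in the list of the current symbol.

All but $O(m)$ adjacent pairs of $Z$ and $Z'$ lie inside pieces. These pairs come in the same order in both words, and grouping them by first symbol preserves this. Together with the tags of their first symbols, they give a common subsequence of $Z^*$ and $Z'^*$ that omits $O(m)$ symbols of each.

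Take $\cS$ to be the words of length at most one, each being its own code. Then hypothesis (i) of Lemma~\ref{lem:ordered} holds for $Z^*,Z'^*$ with $O(m)$ intervals. Take the words $\hat vL_v$ as units. Each has length between $2$ and $T+1$, and occurs once in $Z^*$. Only $O(m)$ of them differ between the two words. So Alice can send the table $v\mapsto\name(\hat vL_v)$, using names for $Z^*$, with capacity $O(m)$. This gives (ii), with $Q=T+\ell+1$, and Bob learns $Z^*$.
\end{proof}

\begin{construction}\label{con:ordered}
Run Stage I and form the units. Replace each unit by its name, using names for the token word $X$. Send Alice's sequence of names by Lemma~\ref{lem:rareordered}. Then apply Lemma~\ref{lem:ordered} to $X$ and $Y$. Here $\cS$ consists of the words of at most $R$ tokens that spell a simple string, and the code of such a word is the rank of that string.
\end{construction}

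\begin{proof}[Proof of Theorem~\ref{thm:ordered}]
The strings $x,y$ are close in order. By Lemma~\ref{lem:units}, Lemma~\ref{lem:rareordered} applies with $m=O(K)$. Hypothesis (i) of Lemma~\ref{lem:ordered}, with $O(K)$ intervals, is Lemma~\ref{lem:tokens}(b). For (ii), a unit either has more than $R$ tokens or spells $x$, which is not simple. So it is not in $\cS$. The bounds on its length and multiplicity are in Lemma~\ref{lem:units}. Bob thus learns the ranks of simple strings whose concatenation is $x$. Each of the three steps takes polynomial time and $O(K\log n)=O(k\log n+t)$ bits.
\end{proof}

\section{Binary codes for block edit errors}\label{sec:codes}

Let $B=\lceil3\log n\rceil$. As in \cite{CJLW18,CJLW19}, a string is \emph{$B$-distinct} if no substring of length $B$ occurs in it twice.

\subsection{Document exchange for a $B$-distinct string}

We use deterministic coin tossing in the following form \cite{CV86,GPS88}. On a union of directed paths with distinct $O(\log n)$-bit labels, a maximal independent set can be computed in $O(\log^*n)$ rounds of communication between neighbors. The labels are used only in the first round. In it, each vertex records the index and value of the first bit in which its label differs from its successor's. A vertex with no successor uses its first bit.

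\begin{lemma}\label{lem:distinct}
If $u\in\{0,1\}^n$ is $B$-distinct and $u,y$ are $(k,t)$-close, then Bob can learn $u$ in polynomial time from $O(k\log n\log^*n+t)$ bits.
\end{lemma}

\begin{proof}
We may assume $t\le n$. For $w\in\{u,y\}$, let $A_0$ be the set of positions $j\le|w|-B+1$. Label $j$ by $w[j,j+B)$ followed by $j$ in binary. Given $A_i$, join consecutive members at distance less than $2^{i+1}$, and let $A_{i+1}$ be the maximal independent set computed as above. By induction, the members of $A_i$ are at least $2^i$ apart, and every member of $A_0$ is within $2^{i+1}$ of one. Call the members of $A_{\lceil\log B\rceil}$ \emph{anchors}. Consecutive anchors are between $B$ and $O(B)$ apart.

Inside a piece the substrings of length $B$ are distinct, so the position part of the labels is not used there. Step $i$ looks a distance $O(2^i\log^*n)$ in the previous set. Hence, for a suitable constant $c$, a position farther than $cB\log^*n$ from both ends of its piece is an anchor in both strings or in neither. Each string has only $O(k\log^*n+t/B)$ other anchors.

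Alice sends the set of strings $u[a,a'+B)$, for consecutive anchors $a<a'$, with capacity $O(k\log^*n+t/B)$. Bob's guess is the corresponding set for $y$. She also sends the prefix of $u$ that ends with the $B$ bits at the first anchor, and the suffix that starts at the last anchor. All these strings have $O(B)$ bits. Since $u$ is $B$-distinct, Bob can chain them together by their overlaps of length $B$.
\end{proof}

\subsection{Encoding and decoding algorithm}

\begin{construction}[Encoding]\label{con:encode}
Let $G$ be the generator of Theorem~\ref{thm:aghp} with $N=n$, $\kappa=2B$ and $\eps=2^{-2B}$, and let $c$ be a large constant.
\begin{enumerate}[nosep]
\item Find a seed $\sigma$ such that $u=\mathsf{msg}\oplus G(\sigma)$ is $B$-distinct and does not contain $0^B$.
\item Compute the sketch of $u$ for $(3k+1,\,t+ck\log n)$-close strings. Use Lemma~\ref{lem:distinct}, or the protocol of Section~\ref{sec:ordered} if there are no transpositions.
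\item Encode $\sigma$ and the sketch by a Reed--Solomon code with $\lceil2\log n\rceil$-bit symbols that corrects $cK$ errors.
\item For each code symbol, write down its index and value in a fixed number of bits, insert a $1$ after every bit, and prefix $0^B1$. Call the result a \emph{packet}.
\item Output $u$ followed by all the packets.
\end{enumerate}
\end{construction}

\begin{construction}[Decoding]
A \emph{candidate} is an interval of the received string that has the length of a packet and begins with $0^B1$.
\begin{enumerate}[nosep]
\item For each index carried by exactly one candidate, take the value of that candidate. Fill in the other symbols arbitrarily, and decode the Reed--Solomon code.
\item Delete all positions covered by candidates, obtaining $y$.
\item Recover $u$ from $y$ and the sketch, and output $u\oplus G(\sigma)$.
\end{enumerate}
\end{construction}

\subsection{Analysis}

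\begin{proof}[Proof of Theorem~\ref{thm:codes}]
Consider the event that two given substrings of $u$ of length $B$ are equal, or that a given one is zero. Each such event holds for $2^B$ of the patterns on some $2B$ output bits of $G$, so it has probability at most $2\cdot2^{-B}$. There are at most $n^2$ events. Hence a suitable seed exists, and it can be found by exhaustive search. A packet has $O(\log n)$ bits, so the redundancy is $O(K\log n)$ plus a constant times the sketch size. This gives both bounds.

The received string is $(3k+1,t)$-close to the codeword. In the codeword, $0^B1$ occurs only at the starts of packets, so a candidate inside a piece is a true packet. All but $O(K)$ packets lie inside pieces. Occurrences of $0^B1$ cannot overlap, so only $O(K)$ candidates are not inside pieces. Thus all but $O(K)$ code symbols are read correctly, and the first decoding step succeeds.

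Now trim one packet length from both ends of every piece. A candidate that meets a trimmed piece lies inside the original piece, and so is a true packet. The bits of $u$ in a trimmed piece therefore survive the deletion. The packet bits in a trimmed piece are all deleted, because their packets lie inside the original piece. So $u$ and $y$ are $(3k+1,\,t+O(k\log n))$-close, and in order if there were no transpositions. The sketch recovers $u$, and hence the message.
\end{proof}

\end{document}
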